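\documentclass[a4paper,11pt]{article}

\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\SoS}{\mathrm{SoS}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\pE}{\widetilde{\mathbb{E}}}
\newcommand{\set}[1]{\left\{ #1 \right\}}
\newcommand{\bu}{\mathbf{u}}
\newcommand{\bv}{\mathbf{v}}
\newcommand{\bw}{\mathbf{w}}
\DeclareMathOperator{\dens}{dens}
\DeclareMathOperator{\vc}{vc}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}{Definition}

\title{Nearly tight Sum-of-Squares lower bounds for Vertex Cover and binary quadratic optimization}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We determine, up to factors of $\log\log n$, how far below 2 the Sum-of-Squares (SoS)/Lasserre hierarchy can approximate \textsc{Vertex Cover} in polynomial or quasi-polynomial time. On graphs with $n$ vertices, we prove that level $r$ has integrality gap at least $2-(\log\log n)^{O(1)}\sqrt{\log(2r)/\log n}$. This nearly matches the upper bound $2-\Omega(1/\sqrt{\log n})$ of Karakostas. The same construction shows that the $O(\sqrt{\log n})$ bound of Agarwal, Charikar, Makarychev and Makarychev for \textsc{Min 2CNF Deletion} is tight for the hierarchy, again up to factors of $\log\log n$. Apart from the classical lower bound for random linear equations, the proof is elementary.

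We also show that Nesterov's ratio $\pi/2$ for maximizing a positive semidefinite form over the hypercube remains tight at every level $o(n)$.
\end{abstract}

\section{Introduction}

The subject of this paper is the quality of semidefinite relaxations for two basic kinds of $0/1$ programs:
$$
\min_{x\in\set{0,1}^n} f(x) \qquad\text{and}\qquad \min_{x\in\set{0,1}^V}\Big\{\sum_{v\in V}x_v ~:~ x_u+x_v\geq 1 \text{ for all } uv\in E\Big\}.
$$
In the first, $f$ is a quadratic polynomial. When $f$ counts the violated clauses of a 2CNF formula, this is \textsc{Min 2CNF Deletion}. The second is \textsc{Vertex Cover} in a graph $G=(V,E)$ with $n$ vertices, and we write $\vc(G)$ for its optimum.

The Sum-of-Squares (SoS)/Lasserre hierarchy~\cite{Lasserre01,Parrilo00} assigns to such a program one semidefinite program (SDP) of size $n^{O(r)}$ for each \emph{level} $r$. The level needed for exactness is well understood. For quadratic $f$ it is $\lceil n/2\rceil$ in the worst case when $n$ is odd~\cite{Laurent03,FSP16}. For higher even degrees and odd $n$, Kurpisz, Lepp\"anen and Mastrolilli~\cite{KLM16} showed that the upper bound of Sakaue, Takeda, Kim and Ito~\cite{STKI17} is attained. Relaxations at those levels have exponential size. Here we ask for tight bounds on the error of the relaxations of moderate size.

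For \textsc{Vertex Cover}, the linear relaxation has integrality gap at most 2. Using the structure theorem of Arora, Rao and Vazirani~\cite{ARV09}, Karakostas~\cite{Karakostas09} proved that an SDP with triangle inequalities has gap $2-\Omega(1/\sqrt{\log n})$. By related methods, Agarwal, Charikar, Makarychev and Makarychev~\cite{ACMM05} obtained the gap $O(\sqrt{\log n})$ for \textsc{Min 2CNF Deletion}. Both SDPs are implied by level 3 of the hierarchy, and it is natural to ask whether higher levels do better.

Gaps tending to 2 are known for several weaker relaxations. These include the SDP of Karakostas itself~\cite{HMM08}, the Lov\'asz--Schrijver SDP hierarchy~\cite{GMPT10} and the Sherali--Adams hierarchy~\cite{CMM09}. The SDP examples are Frankl--R\"odl graphs. Kauers, O'Donnell, Tan and Zhou~\cite{KOTZ14} showed that a constant level of SoS certifies that these graphs have small independence number when their distance parameter is constant. For SoS, Schoenebeck~\cite{Schoenebeck08} proved the gap $7/6-\varepsilon$ at linear levels and Tulsiani~\cite{Tulsiani09} the gap $1.36$ at polynomial levels.

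On the side of complexity, Khot and Regev~\cite{KR08} showed that the Unique Games Conjecture rules out every fixed ratio $2-\varepsilon$, and a recent preprint~\cite{OpenAI26} proves NP-hardness of this ratio. Reductions can often be turned into SoS lower bounds~\cite{Tulsiani09}. However, the graphs of~\cite{OpenAI26} have size at least doubly exponential in $1/\varepsilon^2$. To match the bound of Karakostas one needs graphs of size about $\exp(1/\varepsilon^2)$.

\paragraph*{Our Results.}
Our main result, Theorem~\ref{thm:main}, provides such graphs. At level $r$, the integrality gaps of \textsc{Vertex Cover} and \textsc{Min 2CNF Deletion} are at least
$$
2-(\log\log n)^{O(1)}\sqrt{\frac{\log 2r}{\log n}}
\qquad\text{and}\qquad
\frac{1}{(\log\log n)^{O(1)}}\sqrt{\frac{\log n}{\log 2r}},
$$
respectively. Hence the bounds of~\cite{Karakostas09} and~\cite{ACMM05} are tight up to powers of $\log\log n$ at all constant and polylogarithmic levels $r\geq3$. In the wider range $3\leq r\leq\exp((\log n)^{o(1)})$, the two gaps are $2-(\log n)^{-1/2+o(1)}$ and $(\log n)^{1/2-o(1)}$. For fixed $\varepsilon$, the construction gives the gap $2-\varepsilon$ at level $n^{\varepsilon^2/\mathrm{polylog}(1/\varepsilon)}$.

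Our second result, Theorem~\ref{thm:psd}, is much shorter to prove. It deals with maximizing a positive semidefinite form over $\set{-1,1}^n$. Nesterov~\cite{Nesterov98} showed that the first level has gap at most $\pi/2$. This is tight for that level~\cite{AN06}, and a better constant is NP-hard to achieve~\cite{BRS17}. We show that the gap $\pi/2-\varepsilon$ persists for $\Omega(n)$ levels.

The proof of the main result uses neither PCPs nor long codes. Its central step is an operation on bipartite graphs that we call the \emph{covering product}. A sequence of $k$ vertices is joined to every list that covers it, either by repeating its entries or by naming neighbors of them, and the list has room for only about $\sqrt k$ neighbors. A greedy argument (Lemma~\ref{lem:cover}) shows that if the original graph expands well, then any two dense sets in the product are joined by an edge. The SoS relaxation, in contrast, believes in a sparse set with few neighbors, and so it believes that the product has a nearly perfect separation.

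Several ingredients have earlier sources. Feige~\cite{Feige02} derived bipartite expansion problems from random formulas. Raghavendra and Steurer~\cite{RS10} probed a set of density $a$ with tuples of about $1/a$ vertices. Erased coordinates appear in the test of Bansal and Khot~\cite{BK09}. The greedy argument is in the spirit of Marton's coupling proof of concentration~\cite{Marton86}, and the tensorization in Lemma~\ref{lem:product} is the usual one from hypercontractivity.

\section{The Sum-of-Squares hierarchy}

We use the language of pseudo-expectations. The resulting relaxations are the same as those in~\cite{KLM16}. The \emph{degree} of a function on $\set{0,1}^n$ is the degree of the multilinear polynomial that represents it.

\begin{definition}
A \emph{pseudo-expectation of level $r$} on $\set{0,1}^n$ is a linear functional $\pE$ on the functions of degree at most $2r$ such that $\pE[1]=1$ and $\pE[g^2]\geq0$ whenever $\deg g\leq r$. For a quadratic $f$ and $r\geq1$, the value $\SoS_r(f)$ is the minimum of $\pE[f]$ over all such functionals.
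\end{definition}

\begin{definition}
For a graph $G=(V,E)$, the value $\SoS_r(G)$ is the minimum of $\pE[\sum_v x_v]$ over the pseudo-expectations of level $r+1$ on $\set{0,1}^V$ that satisfy
\begin{equation}\label{eq:edge}
\pE[(x_u+x_v-1)g^2]\geq0\qquad\text{for all } uv\in E \text{ and all $g$ with } \deg g\leq r.
\end{equation}
\end{definition}

We write $\alpha(G)$ for the independence number. Every finite set carries the uniform probability measure, and $\dens$, $\E$ and $\|\cdot\|_p$ refer to that measure in Section~\ref{sec:vc} and in the appendix.

\subsection{Obtaining solutions from random linear constraints}

All our pseudo-expectations come from the following theorem. It is due to Grigoriev and Schoenebeck for parity constraints and to Tulsiani for general codes. See~\cite{KMOW17} for a further generalization.

\begin{theorem}[\cite{Grigoriev01,Schoenebeck08,Tulsiani09}]\label{thm:random}
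Fix a positive integer $\Delta$ and a linear code $\mathcal C\subsetneq\F_2^d$ whose dual has minimum distance at least 3. Draw $\Delta N$ independent constraints $\xi_T+b\in\mathcal C$ on $\xi\in\set{0,1}^N$, where $T$ is a uniform ordered $d$-tuple of distinct indices and $b$ is uniform in $\F_2^d$. There is a constant $\gamma>0$ such that, with probability $1-o(1)$ as $N\to\infty$, some pseudo-expectation $\pE$ of level $\lfloor\gamma N\rfloor$ satisfies
\begin{equation}\label{eq:sat}
\pE[(1-e)g]=0
\end{equation}
for the indicator function $e$ of every constraint and every $g$ of degree at most $\gamma N$.
\end{theorem}

We pass to other problems by substitution. Let $y_1,\dots,y_n:\set{0,1}^N\to\set{0,1}$ have degree at most $D$, and let $rD\leq\gamma N$. Then $g\mapsto\pE[g(y_1,\dots,y_n)]$ is a pseudo-expectation of level $r$ on $\set{0,1}^n$, because substitution preserves squares and multiplies degrees by at most $D$.

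\section{Tightness of the upper bounds for Vertex Cover and Min 2CNF Deletion}\label{sec:vc}

\begin{theorem}\label{thm:main}
There is an absolute constant $c$ such that the following holds for all sufficiently large $n$ and all $r\geq1$, with
$$
\varepsilon=(\ln\ln n)^c\sqrt{\frac{\ln 2r}{\ln n}}.
$$
\begin{enumerate}
\item[(a)] Some simple unweighted graph $G$ on $n$ vertices has $\vc(G)>0$ and $\vc(G)\geq(2-\varepsilon)\SoS_r(G)$.
\item[(b)] For some unsatisfiable 2CNF formula on $n$ variables, the number $f$ of violated clauses satisfies $\SoS_r(f)\leq\varepsilon\min_x f(x)$.
\end{enumerate}
\end{theorem}

\subsection{Proof of Theorem~\ref{thm:main}}

\paragraph*{Relations.}
A \emph{relation} $X=(U,W,\to)$ is a bipartite graph with nonempty finite sides $U$ and $W$, where $u\to w$ denotes an edge. We write $\Gamma(T)$ for the neighborhood of $T\subseteq U$. For $f:U\to\R_{\geq0}$ we put $f^*(w)=\max_{u\to w}f(u)$, an empty maximum being 0. In a product $X_1\times X_2$, two pairs are adjacent if they are adjacent in both coordinates. We need two notions of expansion.

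\begin{definition}
A relation $X$ is a \emph{$\delta$-disperser} if any $A\subseteq U$ and $B\subseteq W$ of densities greater than $\delta$ are joined by an edge. For $p,\Lambda\geq1$, it is \emph{$(p,\Lambda)$-spreading} if $\|f\|_p\leq\Lambda\,\E f^*$ for every $f:U\to\R_{\geq0}$.
\end{definition}

Taking $f$ to be an indicator function, we see that a $(p,\Lambda)$-spreading relation satisfies
\begin{equation}\label{eq:profile}
\dens(T)\leq\big(\Lambda\dens\Gamma(T)\big)^p\qquad\text{for all } T\subseteq U.
\end{equation}
Both notions behave well under products. The routine proof is in the appendix.

\begin{lemma}\label{lem:product}
If $X_i$ is a $\delta_i$-disperser for $i=1,2$, then $X_1\times X_2$ is a $(\delta_1+\delta_2)$-disperser. If $X_i$ is $(p,\Lambda_i)$-spreading for $i=1,2$, then $X_1\times X_2$ is $(p,\Lambda_1\Lambda_2)$-spreading.
\end{lemma}

The next two lemmas convert each notion into the other. For an integer $t\geq2$, the \emph{$t$-erasure} of $X$ has sides $U$ and $W\times\set{1,\dots,t}$. It joins $u$ to $(w,i)$ if $u\to w$ or $i=t$.

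\begin{lemma}\label{lem:erase}
If $X$ is a $t^{-p}$-disperser, then its $t$-erasure is $(p,(1-1/t)^{-2})$-spreading.
\end{lemma}
\begin{proof}
Let $f\geq0$ and $M=\max f$, and let $\theta$ be the largest value of $f$ with $\dens\set{f\geq\theta}>t^{-p}$. Then $\dens\set{f>\theta}\leq t^{-p}$, so $\|f\|_p\leq\theta+M/t$. In $X$, the neighborhood of $\set{f\geq\theta}$ has density at least $1-t^{-p}\geq1-1/t$. In the erasure we therefore have
$$
\E f^*\geq(1-1/t)^2\,\theta+M/t\geq(1-1/t)^2\|f\|_p. \qedhere
$$
\end{proof}

\paragraph*{The covering product.}
For positive integers $k$ and $j$, the relation $X[k,j]$ has sides $U^k$ and $U^{k+j}\times W^j$. It joins $\bu$ to $(\bv,\bw)$ if $(\bv,\bw)$ \emph{covers} $\bu$. This means that every entry of $\bu$ is an entry of $\bv$ or is adjacent in $X$ to an entry of $\bw$.

\begin{lemma}\label{lem:cover}
Let $X$ be $(p,\Lambda)$-spreading with $p\geq5/2$. If $k\geq32$ and $j\geq2p\Lambda\sqrt k\ln k$, then $X[k,j]$ is a $\delta$-disperser for $\delta=e^{16}k^{-(p-2)/4}$.
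\end{lemma}
\begin{proof}
Let $A\subseteq U^k$ and $B\subseteq U^{k+j}\times W^j$ have densities greater than $\delta$. We build adjacent members of $A$ and $B$ entry by entry.

A \emph{state} is a triple of sequences $(\bu,\bv,\bw)$, of lengths at most $k$, $k+j$ and $j$, such that $(\bv,\bw)$ covers $\bu$. Let $A(\bu)$ be the probability that a uniformly random completion of $\bu$ lies in $A$, and define $B(\bv,\bw)$ in the same way. The \emph{value} of the state is $A(\bu)B(\bv,\bw)$, which is at most 1. When the value is positive and none of the three sequences has full length, put
$$
\varphi(u)=\frac{A(\bu u)}{A(\bu)},\qquad
\chi(u)=\frac{B(\bv u,\bw)}{B(\bv,\bw)},\qquad
\eta(w)=\frac{B(\bv,\bw w)}{B(\bv,\bw)}.
$$
These functions are nonnegative and have mean 1. Each of the following moves leads to a new state, and multiplies the value by the factor shown.
\begin{center}
\begin{tabular}{cll}
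1. & append $u$ to $\bv$ & $\chi(u)$\\
2. & append $w$ to $\bw$ & $\eta(w)$\\
3. & append $u$ to $\bu$ and $w$ to $\bw$, where $u\to w$ & $\varphi(u)\eta(w)$\\
4. & append $u$ to both $\bu$ and $\bv$ & $\varphi(u)\chi(u)$
\end{tabular}
\end{center}
Let $\kappa=1/(2\Lambda\sqrt k)$. A move is \emph{gaining} if it is of kind 1, 2 or 3 and has factor at least $1+\kappa$.

\medskip\noindent
\emph{Claim. If no sequence has full length, the value is at least $k^{1-p/2}$, and there is no gaining move, then some move of kind 4 has factor at least $1-16/k$.}
\medskip

We first bound the upper tail of $\varphi$. Since there is no gaining move, $\chi<1+\kappa$ and $\eta<1+\kappa$ everywhere. For $0<s\leq1$ let $T_s=\set{\varphi\geq1+s}$. On $\Gamma(T_s)$ we have $\eta<(1+\kappa)/(1+s)$, and so $1+\kappa-\eta\geq s/2$ there. The function $1+\kappa-\eta$ is nonnegative with mean $\kappa$, so Markov's inequality gives $\dens\Gamma(T_s)\leq2\kappa/s$. By~\eqref{eq:profile},
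\begin{equation}\label{eq:tail}
\dens(T_s)\leq(s\sqrt k)^{-p}\qquad(0<s\leq1).
\end{equation}
Moreover $\varphi\leq1/A(\bu)\leq k^{p/2-1}$, by the assumption on the value.

Put $z=\max\set{\varphi-1,\chi-1,0}$. Pointwise,
$$
\frac{z^2}{1+z}\leq\kappa^2+\min\set{(\varphi-1)_+,1}^2+\varphi\,\mathbf 1_{T_1}.
$$
Taking expectations and using~\eqref{eq:tail} and $p\geq5/2$, we get
\begin{equation}\label{eq:z}
\begin{split}
\E\frac{z^2}{1+z}&\leq\frac1{4k}+\int_0^\infty2s\min\set{1,(s\sqrt k)^{-p}}ds+k^{p/2-1}k^{-p/2}\\
&=\frac1k\Big(\frac14+\frac p{p-2}+1\Big)\leq\frac{25}{4k}.
\end{split}
\end{equation}

Now let $m=\max_u\varphi(u)\chi(u)$. At every $u$ we have
\begin{equation}\label{eq:pointwise}
\varphi+\chi\leq1+z+\frac m{1+z}=2+\frac{z^2}{1+z}-\frac{1-m}{1+z}.
\end{equation}
Indeed, if $z>0$, then the larger of $\varphi$ and $\chi$ equals $1+z$ and the smaller is at most $m/(1+z)$. If $z=0$, then $(1-\varphi)(1-\chi)\geq0$ gives $\varphi+\chi\leq1+m$. The left side of~\eqref{eq:pointwise} has mean 2, so $(1-m)\,\E\frac1{1+z}\leq\frac{25}{4k}$ by~\eqref{eq:z}. Finally $\E z\leq\E\varphi+\kappa\leq3/2$, and Jensen's inequality gives $\E\frac1{1+z}\geq2/5$. Thus $1-m\leq16/k$, which proves the claim.

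Start from three empty sequences. This state has value greater than $\delta^2=e^{32}k^{1-p/2}$. While $\bu$ has length less than $k$, make a gaining move if one exists, and otherwise make the move given by the claim. At most $k$ moves of kind 4 are made, and $(1-16/k)^k\geq e^{-32}$. So whenever exactly $g$ gaining moves have been made, the value is greater than $k^{1-p/2}(1+\kappa)^g$. Since the value is at most 1,
$$
g<\frac{(p/2)\ln k}{\ln(1+\kappa)}\leq\frac{p\ln k}{\kappa}\leq j.
$$
In particular $\bw$ has length at most $g<j$, and $\bv$ has length at most $k+g<k+j$. The conditions on the lengths and on the value in the claim therefore hold at every step, and the process stops with $\bu$ of length $k$ and a positive value. Then $\bu\in A$, and some completion of $(\bv,\bw)$ lies in $B$. That completion still covers $\bu$.
\end{proof}

\paragraph*{What the relaxation believes.}
Consider a system of equations $\xi_{i_1}+\xi_{i_2}+\xi_{i_3}=b$ over $\F_2$ in $N$ variables, and let $\sigma(\xi)$ be the fraction of equations that $\xi$ satisfies. The next definition says that a solution of the system would yield a subset of $U$ of density $a$ whose neighborhood has density at most $b$.

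\begin{definition}\label{def:type}
Let $a,b\in[0,1]$. A relation has \emph{type $(a,b)$ and width $\ell$} if $|U|,|W|\leq N^{2\ell}$ and there are functions $s_u,s_w:\set{0,1}^N\to\set{0,1}$ of degree at most $3\ell$, one for each $u\in U$ and $w\in W$, such that
\begin{enumerate}
\item[(i)] $s_u\leq s_w$ pointwise whenever $u\to w$;
\item[(ii)] $\E_u s_u=P(\sigma)$ and $\E_w s_w=Q(\sigma)$ for univariate polynomials $P,Q$ of degree at most $\ell$ with $P(1)=a$ and $Q(1)=b$.
\end{enumerate}
\end{definition}

\begin{lemma}\label{lem:type}
Let $X$ have type $(a,b)$ and width $\ell$.
\begin{enumerate}
\item[(a)] The power $X^q$ has type $(a^q,b^q)$ and width $q\ell$.
\item[(b)] For $t\leq N$, the $t$-erasure of $X$ has type $(a,\,b+(1-b)/t)$ and width $\ell+1$.
\item[(c)] $X[k,j]$ has width $(k+2j)\ell$ and a type $(a',b')$ with $a'=1-(1-a)^k$ and $0\leq b'-a'\leq j(a+b)$.
\end{enumerate}
\end{lemma}
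\begin{proof}
For (a), assign to a tuple the product of the functions of its entries. For (b), assign $s_w$ to $(w,i)$ if $i<t$, and the constant 1 if $i=t$. For (c), assign to $\bu$ and to $(\bv,\bw)$ the OR of the functions of their entries. Condition (i) and the bounds on sizes and degrees are immediate in each case. The new pairs of polynomials are $(P^q,Q^q)$, then $(P,\,Q+(1-Q)/t)$, and lastly
$$
\big(1-(1-P)^k,\ 1-(1-P)^{k+j}(1-Q)^j\big).
$$
In the last case $b'-a'=(1-a)^k\big(1-(1-a)^j(1-b)^j\big)$, which lies in $[0,j(a+b)]$.
\end{proof}

Suppose that we apply the covering product with $k\approx1/a$. Then $a'$ is a constant, while $b'-a'$ is about $\Lambda b/\sqrt a$, up to a logarithm. So we make progress as soon as $\Lambda b\ll\sqrt a$. If $\Lambda b=O(a)$, then $b'-a'$ is about $1/\sqrt k$ at the price of a factor $k$ in the width, and this is the rate that Theorem~\ref{thm:main} requires. We will use the product twice, the first time in order to reach $\Lambda b=O(a)$.

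\paragraph*{The starting relation.}
A \emph{literal} is a pair $(i,\beta)\in\set{1,\dots,N}\times\set{0,1}$, which stands for the statement $\xi_i=\beta$. Let $U_0$ be the set of pairs that consist of an equation of the system and one of the four assignments to its three variables that satisfy it. Each $u\in U_0$ determines three literals $u_1,u_2,u_3$. The following is a standard union bound, given in the appendix.

\begin{lemma}\label{lem:quasi}
Let $\Delta=4\cdot10^{12}$. With probability $1-o(1)$, a random system of $\Delta N$ equations satisfies
\begin{equation}\label{eq:quasi}
\E_{u\in U_0}\,h(u_1)h(u_2)h(u_3)\leq(\E h)^3+10^{-6}(\max h)^3
\end{equation}
for every nonnegative function $h$ on the literals.
\end{lemma}

The equations are the constraints of Theorem~\ref{thm:random} for the even-weight code of length 3. For every large $N$, we fix a system that satisfies both~\eqref{eq:quasi} and the conclusion of that theorem. Note that $\gamma$ is now an absolute constant.

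\begin{lemma}\label{lem:start}
There is a $(5/2,\,1.01)$-spreading relation $X_0$ of type $(1/4,\,48.5/101)$ and width 1.
\end{lemma}
\begin{proof}
The left side is $U_0$, which has $4\Delta N$ elements. The right side consists of
\begin{itemize}
\item 10 copies of each $u\in U_0$, adjacent to $u$ only;
\item $180\Delta$ copies of each literal, adjacent to every $u$ that determines this literal;
\item $4\Delta N$ further vertices, adjacent to all of $U_0$.
\end{itemize}
The sizes of these parts are in the ratio $10:90:1$. To $u$ and to its copies assign the indicator that $u_1,u_2,u_3$ are all true. To a copy of a literal assign the indicator that it is true, and to the remaining vertices assign the constant 1. The two averages are $\sigma/4$ and $(10\sigma/4+45+1)/101$. This gives the type and, for large $N$, the width.

Let $f\geq0$ on $U_0$, let $M=\max f$, and let $h$ be the function that $f^*$ defines on the literals. Then $f(u)^3\leq h(u_1)h(u_2)h(u_3)$, so~\eqref{eq:quasi} gives $\|f\|_3\leq\E h+M/100$. By H\"older's inequality and the weighted AM--GM inequality,
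$$
\|f\|_{5/2}\leq\|f\|_1^{1/10}\|f\|_3^{9/10}\leq0.1\,\E f+0.9\,\E h+0.01M=1.01\,\E f^*. \qedhere
$$
\end{proof}

For $X_0$ we have $\Lambda b=0.97\sqrt a$. This small margin is all that we need.

\paragraph*{Amplification.}
The widths in the next two lemmas depend only on $t$ and on $K$, respectively, and not on $N$. All implied constants are absolute.

\begin{lemma}\label{lem:round1}
For every large integer $t$ there is a $t^{-4}$-disperser $X_1$ of width $t^{O(1)}$ and of a type $(a_1,b_1)$ with $1/2\leq a_1\leq3/4$ and $b_1\leq a_1+1/t$.
\end{lemma}
\begin{proof}
Let $q=\lceil40\ln t\rceil$. By Lemmas~\ref{lem:product} and~\ref{lem:type}, the power $X_0^q$ is $(5/2,\Lambda)$-spreading with $\Lambda=1.01^q$. It has width $q$, and its type $(a,b)$ satisfies $a=4^{-q}\leq b$ and $\Lambda b=0.97^q2^{-q}$. Put
$$
k=4^q,\qquad j=\lceil5\Lambda\sqrt k\ln k\rceil\leq8q\Lambda2^q,\qquad X_1=X_0^q[k,j].
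$$
By Lemma~\ref{lem:cover}, $X_1$ is an $e^{16}2^{-q/4}$-disperser, and $e^{16}2^{-q/4}\leq t^{-4}$ for large $t$. By Lemma~\ref{lem:type}, its width is $(k+2j)q=t^{O(1)}$, and $a_1=1-(1-1/k)^k\in[1/2,3/4]$. Since $0.97^q\leq t^{-1.2}$, for large $t$ we also have
$$
b_1-a_1\leq2jb\leq16q\cdot0.97^q\leq1/t. \qedhere
$$
\end{proof}

\begin{lemma}\label{lem:round2}
For every large integer $K\leq N$ there is an $O(1/\sqrt K)$-disperser $X_2$ of width $K(\ln K)^{O(1)}$ and of a type $(a_2,b_2)$ with $1/4\leq a_2\leq3/4$ and $0\leq b_2-a_2=O(\ln K/\sqrt K)$.
\end{lemma}
\begin{proof}
Take $X_1$ from Lemma~\ref{lem:round1} with $t=\lceil4\ln K\rceil$. Let $q$ be the least integer with $a_1^q\leq1/K$. Then $q\leq t$, because $a_1\leq3/4$. Let $Y$ be the $q$-th power of the $t$-erasure of $X_1$. Since $(1-1/t)^{-2t}\leq16$, Lemmas~\ref{lem:erase} and~\ref{lem:product} show that $Y$ is $(4,16)$-spreading. By Lemma~\ref{lem:type} it has width $(\ln K)^{O(1)}$, and its type $(a,b)$ satisfies
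$$
\frac1{2K}<a=a_1^q\leq\frac1K,\qquad b\leq(a_1+2/t)^q\leq(1+4/t)^t\,a\leq\frac{e^4}K.
$$
Put $j=\lceil128\sqrt K\ln K\rceil$ and $X_2=Y[K,j]$. By Lemma~\ref{lem:cover}, $X_2$ is an $e^{16}K^{-1/2}$-disperser. By Lemma~\ref{lem:type} it has the stated width, $a_2=1-(1-a)^K$ lies in $[1/4,3/4]$, and $0\leq b_2-a_2\leq j(1+e^4)/K$.
\end{proof}

\paragraph*{The graph.}
It remains to turn the bipartite relation into an ordinary graph in which the relaxation sees an independent set of density almost $1/2$.

\begin{lemma}\label{lem:graph}
There is an absolute constant $c_1\geq1$ such that the following holds for every large integer $K$ and every $r\geq1$, with some $\tau=O(\ln^2K/\sqrt K)$. There is a simple graph $G=(V,E)$ with
$$
\ln|V|\leq K(\ln K)^{c_1}\ln2r\qquad\text{and}\qquad\alpha(G)\leq\tau|V|,
$$
and there is a pseudo-expectation $\pE'$ of level $r+1$ on $\set{0,1}^V$ that satisfies~\eqref{eq:edge} as well as
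$$
\pE'\Big[\sum_v x_v\Big]\leq\Big(\frac12+\tau\Big)|V|\qquad\text{and}\qquad\pE'[(1-x_u)(1-x_v)]=0\quad\text{for all } uv\in E.
$$
\end{lemma}
\begin{proof}
Let $\ell\geq K$ be the width in Lemma~\ref{lem:round2}. Put $L=\lceil2\ln K\rceil$, $D=6L\ell$ and $N=\lceil(r+1)D/\gamma\rceil$, where we may assume $\gamma\leq1$. Let $X_2=(U,W,\to)$ be the relation of Lemma~\ref{lem:round2} for this $N$. It is a $\delta$-disperser with $\delta=O(1/\sqrt K)$.

Let $V_0=U^L\times W^L$. Join $(\bu,\bw)$ and $(\bu',\bw')$ if
$$
u_i\to w_i'\quad\text{and}\quad u_i'\to w_i\qquad\text{for } i=1,\dots,L.
$$
We obtain $G$ by deleting all vertices that are joined to themselves. The bound on $|V|$ follows from $|V_0|\leq N^{4L\ell}$ and $\ln N=O(\ln K\cdot\ln2r)$.

\emph{Independent sets.} Exchanging the two sides of a $\delta$-disperser gives a $\delta$-disperser. By Lemma~\ref{lem:product}, the product of $L$ copies of $X_2$ and $L$ copies with sides exchanged is a $2L\delta$-disperser between $U^L\times W^L$ and $W^L\times U^L$. Let $I\subseteq V$ have more than $2L\delta|V_0|$ elements. Applying the disperser property to $I$ and $\set{(\bw,\bu):(\bu,\bw)\in I}$, we find two members of $I$ that are joined. They are distinct, since they were not deleted. Hence $\alpha(G)\leq2L\delta|V_0|$.

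\emph{The pseudo-expectation.} With the functions of Definition~\ref{def:type}, form the binary numbers
$$
S_{\bu}=\sum_{i=1}^L2^is_{u_i},\qquad S_{\bw}=\sum_{i=1}^L2^is_{w_i}.
$$
For $v=(\bu,\bw)$ let $y_v:\set{0,1}^N\to\set{0,1}$ be the indicator of $S_{\bu}>S_{\bw}$. It has degree at most $D$. If $v$ and $v'=(\bu',\bw')$ are joined, then $y_vy_{v'}=0$ pointwise. Otherwise, at some $\xi$, we would have
$$
S_{\bu}>S_{\bw}\geq S_{\bu'}>S_{\bw'}\geq S_{\bu}.
$$
In particular $y_v=0$ for every deleted vertex.

Let $\pE$ be given by Theorem~\ref{thm:random}, and define $\pE'$ by the substitution $x_v=1-y_v$. It has level $r+1$ because $(r+1)D\leq\gamma N$. For an edge $vv'$, the function $(1-x_v)(1-x_{v'})$ becomes identically 0. The function $x_v+x_{v'}-1$ becomes $1-y_v-y_{v'}$, which takes values in $\set{0,1}$ and so equals its own square. This proves~\eqref{eq:edge}.

\emph{The objective value.} For $a,b\in[0,1]$, let $F(a,b)$ be the probability that a number with $L$ independent bits of mean $a$ exceeds an independent number with $L$ independent bits of mean $b$. This is a polynomial in $a,b$ of degree at most $2L$. For fixed $\xi$ and uniform $v\in V_0$, the $2L$ bits $s_{u_i}(\xi),s_{w_i}(\xi)$ are independent. Therefore
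$$
\E_{v\in V_0}\,y_v=R(\sigma),\qquad\text{where } R=F(P,Q)
$$
is a univariate polynomial of degree at most $2L\ell$. The difference $R(\sigma)-R(1)$ is $1-\sigma$ times a function of degree at most $D$. So~\eqref{eq:sat} gives $\pE[R(\sigma)]=R(1)=F(a_2,b_2)$.

Two independent numbers with bits of mean $a_2\in[1/4,3/4]$ are equal with probability at most $(5/8)^L\leq K^{-1/2}$. Raising the mean of $L$ bits from $a_2$ to $b_2$ changes any probability by at most $L(b_2-a_2)$. Hence
$$
F(a_2,b_2)\geq\frac{1-K^{-1/2}}2-L(b_2-a_2)=:\frac12-\tau_0,\qquad\tau_0=O(\ln^2K/\sqrt K).
$$
We conclude that $\sum_{v\in V}\pE[y_v]\geq(1/2-\tau_0)|V_0|\geq(1/2-\tau_0)|V|$. Since $\pE[y_v]\leq1$, the first inequality also gives $|V|\geq|V_0|/4$ for large $K$. The lemma follows with $\tau=\max\set{\tau_0,8L\delta}$.
\end{proof}

\paragraph*{The two gaps.}
Let $G$ be the graph of Lemma~\ref{lem:graph}, with $K$ large enough that $\tau\leq1/9$. Then
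$$
\vc(G)\geq(1-\tau)|V|\geq(2-6\tau)\Big(\frac12+\tau\Big)|V|\geq(2-6\tau)\,\SoS_r(G).
$$
Next, let $\mathcal M$ be a maximal matching of $G$. The unmatched vertices are independent, so there are at most $\tau|V|$ of them. Consider the formula with a clause $x_u\vee x_v$ for each $uv\in E$ and a clause $\neg x_u\vee\neg x_v$ for each $uv\in\mathcal M$. The number of violated clauses is
$$
f(x)=\sum_{uv\in E}(1-x_u)(1-x_v)+\sum_{uv\in\mathcal M}x_ux_v.
$$
If the first sum equals $m$, then $x$ has at most $\alpha(G)+m$ zeros, and so the second sum is at least $|\mathcal M|-\alpha(G)-m$. Thus $\min f\geq|\mathcal M|-\alpha(G)\geq(1-3\tau)|V|/2\geq|V|/3$. On the other hand, $\pE'$ vanishes on the first sum, and $\pE'[x_ux_v]=\pE'[x_u+x_v-1]$ on every edge. Hence
$$
\SoS_r(f)\leq\pE'[f]\leq\Big(\frac12+\tau\Big)|V|-|\mathcal M|\leq2\tau|V|\leq6\tau\min f.
$$

Finally we choose $K$. Set $c=3+c_1/2$. If $\varepsilon\geq1$, then any graph with an edge and any unsatisfiable formula will do. Otherwise let
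$$
K=\left\lfloor\frac{\ln n}{(\ln\ln n)^{c_1}\ln2r}\right\rfloor=\left\lfloor\frac{(\ln\ln n)^6}{\varepsilon^2}\right\rfloor.
$$
For large $n$, this $K$ is large and is at most $\ln n$. So $|V|\leq n$ and $\tau=O(\varepsilon/\ln\ln n)$, which gives $6\tau\leq\varepsilon$. We add isolated vertices, or unused variables, to reach exactly $n$. This completes the proof of Theorem~\ref{thm:main}. \qed

\medskip
For fixed $\varepsilon$, one can instead take $K=\varepsilon^{-2}\,\mathrm{polylog}(1/\varepsilon)$ in Lemma~\ref{lem:graph} and let $r$ grow. This gives the gap $2-\varepsilon$ at level $n^{\varepsilon^2/\mathrm{polylog}(1/\varepsilon)}$ that was stated in the introduction.

\section{Level bounds for maximizing a positive semidefinite form}

In this section the variables take values in $\set{-1,1}$, which is an affine change of coordinates, and $\|\cdot\|$ is the Euclidean norm. For $A\succeq0$, Nesterov~\cite{Nesterov98} proved that every pseudo-expectation of level 1 satisfies $\pE[x^\top Ax]\leq\frac\pi2\max_x x^\top Ax$. We show that a linear number of levels is needed to improve the constant.

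\begin{theorem}\label{thm:psd}
For every $\varepsilon>0$ there is $\gamma'>0$ such that, for all large $n$, there are a nonzero positive semidefinite $n\times n$ matrix $A$ and a pseudo-expectation $\pE'$ of level $\lfloor\gamma'n\rfloor$ on $\set{-1,1}^n$ with
$$
\pE'[x^\top Ax]\geq\Big(\frac\pi2-\varepsilon\Big)\max_{x\in\set{-1,1}^n}x^\top Ax.
$$
\end{theorem}

\begin{proof}
Let $d=4^s$ and $\Delta$ be large constants. By adding zero rows and columns to $A$, we may assume that $n=\Delta N$. Let $\mathcal C\subseteq\F_2^d$ be the code of affine functions on $\F_2^s\times\F_2^s$. Its dual has minimum distance 4. Let $\beta\in\F_2^d$ be the table of the inner product function. Then $\sum_i(-1)^{\beta_i+\omega_i}=\pm\sqrt d$ for every $\omega\in\mathcal C$.

Draw $n$ constraints as in Theorem~\ref{thm:random}. To the $k$-th constraint $\xi_T+b\in\mathcal C$ associate the vector $m_k\in\R^N$ that has the entry $(-1)^{\beta_i+b_i}/\sqrt d$ in position $T_i$, for $i=1,\dots,d$, and zeros elsewhere. The $m_k$ are independent unit vectors with uniform supports and uniform signs. Let $M$ be the matrix with rows $m_k$, and let $A=MM^\top$.

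\emph{The relaxation.} Let $\zeta_i=(-1)^{\xi_i}$, and let $y_k$ be the sign of $\langle m_k,\zeta\rangle$, with the sign of 0 taken to be 1. Each $y_k$ has degree at most $d$, so the substitution $x_k=y_k$ gives a pseudo-expectation $\pE'$ of level $\lfloor\gamma N/d\rfloor$. Whenever the $k$-th constraint holds, $y_k\langle m_k,\zeta\rangle=1$. By~\eqref{eq:sat} we get $\pE[\langle M^\top y,\zeta\rangle]=n$. Expanding $\pE[\|M^\top y-\Delta\zeta\|^2]\geq0$ now yields
$$
\pE'[x^\top Ax]=\pE[\|M^\top y\|^2]\geq2\Delta n-\Delta^2N=n^2/N.
$$

\emph{The integral optimum.} Let $\mathcal B=\set{z\in\R^N:\|z\|^2\leq N}$. Then
\begin{equation}\label{eq:dual}
\max_x x^\top Ax=\frac1N\Big(\sup_{z\in\mathcal B}\sum_{k=1}^n|\langle m_k,z\rangle|\Big)^2.
\end{equation}
Fix $z\in\mathcal B$. Let $Z$ be the sum of $d$ independent copies of $\pm z_i/\sqrt d$, with a uniform index $i$ and a uniform sign. The characteristic function of one summand is real and is at least $1-\theta^2/(2d)$ at $\theta$. Since $d$ is even,
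$$
\E|Z|=\frac2\pi\int_0^\infty\frac{1-\E\cos\theta Z}{\theta^2}\,d\theta\leq
I_d:=\frac2\pi\int_0^\infty\frac{1-\big(1-\frac{\theta^2}{2d}\big)_+^d}{\theta^2}\,d\theta.
$$
By dominated convergence, $I_d\to\sqrt{2/\pi}$ as $d\to\infty$. The variable $\langle m_k,z\rangle$ is distributed as $Z$ conditioned on the $d$ indices being distinct. Therefore $\E|\langle m_k,z\rangle|\leq I_d/(1-d^2/N)$.

To make this uniform in $z$, we use symmetrization and the contraction principle~\cite{LT91}. With independent uniform signs $\rho_k$,
$$
\E\sup_{z\in\mathcal B}\sum_k\big(|\langle m_k,z\rangle|-\E|\langle m_k,z\rangle|\big)
\leq2\,\E\sup_{z\in\mathcal B}\sum_k\rho_k\langle m_k,z\rangle\leq2\sqrt{Nn}.
$$
The supremum on the left is nonnegative, since $0\in\mathcal B$. By Markov's inequality it is at most $4n/\sqrt\Delta$ with probability at least $1/2$. For large $N$, some outcome satisfies both this bound and the conclusion of Theorem~\ref{thm:random}. For that outcome~\eqref{eq:dual} gives
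$$
\max_x x^\top Ax\leq\frac{n^2}N\Big(\frac{I_d}{1-d^2/N}+\frac4{\sqrt\Delta}\Big)^2.
$$
The last factor is arbitrarily close to $2/\pi$ when $d$, $\Delta$ and then $N$ are large enough.
\end{proof}

\textbf{Open question.} Theorem~\ref{thm:main} identifies the exponent of $\log n$ only when $\log r=(\log n)^{o(1)}$. For high levels, Manurangsi and Trevisan~\cite{MT18} obtain the ratio $2-\Omega(1/\sqrt{\log(n/r)})$ for \textsc{Vertex Cover}. Our construction does not reach this bound, because each of the $K$ entries of a vertex contributes at least $\log r$ to $\log n$. Is their bound tight at all levels? Our method also does not apply to the edge deletion problems \textsc{Min UnCut} and \textsc{Sparsest Cut}, and we ask whether their gaps at constant levels are $(\log n)^{1/2-o(1)}$ as well.

\appendix
\section*{Appendix}

\section{Deferred proofs}

\begin{proof}[Proof of Lemma~\ref{lem:product}]
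Let $A\subseteq U_1\times U_2$ and $B\subseteq W_1\times W_2$ have densities greater than $\delta_1+\delta_2$. The elements $u_1$ whose fiber in $A$ has density greater than $\delta_2$ form a set of density greater than $\delta_1$. The same holds for $B$. Since $X_1$ is a $\delta_1$-disperser, these two sets are joined by an edge $u_1\to w_1$. Since $X_2$ is a $\delta_2$-disperser, the fibers over $u_1$ and $w_1$ are joined by an edge as well.

For the second statement, let $f\geq0$ on $U_1\times U_2$ and put $g(u_1,w_2)=\max_{u_2\to w_2}f(u_1,u_2)$. For each $u_1$ we have $\|f(u_1,\cdot)\|_p\leq\Lambda_2\,\E_{w_2}g(u_1,w_2)$. We take the $p$-norm in $u_1$, apply Minkowski's inequality, and then use that $X_1$ is spreading:
$$
\|f\|_p\leq\Lambda_2\,\E_{w_2}\|g(\cdot,w_2)\|_p\leq\Lambda_1\Lambda_2\,\E_{w_1,w_2}\max_{u_1\to w_1}g(u_1,w_2)=\Lambda_1\Lambda_2\,\E f^*. \qedhere
$$
\end{proof}

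\begin{proof}[Proof of Lemma~\ref{lem:quasi}]
Put $\mu=10^{-6}$, so that $\Delta=4/\mu^2$. First let $h$ be the indicator of a fixed set $H$ of literals. The left side of~\eqref{eq:quasi} is an average of $\Delta N$ independent variables in $[0,1]$, one for each equation. A random satisfying assignment of a random equation consists of three uniform literals, conditioned on their variables being distinct. This condition fails with probability at most $3/N$, so each of the variables has mean at most $\dens(H)^3+3/N$. By Hoeffding's inequality, the average exceeds its mean by more than $\mu/2$ with probability at most $e^{-\Delta N\mu^2/2}=e^{-2N}$. There are $4^N$ sets $H$. So with probability $1-o(1)$, every $H$ satisfies
\begin{equation}\label{eq:sets}
\Pr_{u\in U_0}[u_1,u_2,u_3\in H]\leq\dens(H)^3+\frac\mu2+\frac3N.
\end{equation}

For a general $h\neq0$ we may assume $\max h=1$, by homogeneity. Put each literal $\lambda$ into $H$ independently with probability $h(\lambda)$. The literals $u_1,u_2,u_3$ are distinct, so the expectation of the left side of~\eqref{eq:sets} is the left side of~\eqref{eq:quasi}. The expectation of $\dens(H)^3$ is at most $(\E h)^3+3/(2N)$. This proves~\eqref{eq:quasi} for large $N$.
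\end{proof}

\end{document}
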